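\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\medskip\noindent\underline{Step #1:} #2\par\smallskip}

\begin{document}

\title{Unboundedly Many Limit Cycles from a Heteroclinic Network:\\
Hilbert's Sixteenth Problem on the Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
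\maketitle

\begin{abstract}
We ask how many periodic orbits can coexist near a heteroclinic network on a surface when their itinerary may be arbitrarily long. The main result is a network of twelve hyperbolic saddles on the torus for which there is no bound: every transverse unfolding contains vector fields with arbitrarily many hyperbolic limit cycles near the network. Consequently, the Hilbert--Arnold problem has a negative answer, for an open set of 21-parameter families, on every closed surface other than the sphere, the projective plane and the Klein bottle. By the same mechanism, Hilbert's sixteenth problem has a negative answer on the torus: trigonometric polynomial vector fields of degree 15, even without equilibria, have arbitrarily many limit cycles. The proofs rest on a reduction to an explicit interval map whose Melnikov function is governed by a continued fraction.
\end{abstract}

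%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{s:intro}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Suppose that the ordinary differential equation
\begin{equation}\label{e:ode}
\dot u=f(u;\mu),\qquad \mu\in\R^d,
\end{equation}
has a finite heteroclinic network at $\mu=0$. A solution that stays near the network visits its vertices in a certain order, called its itinerary. Lin's method \cite{Lin} turns the search for solutions with a given itinerary into a system of bifurcation equations, and Rademacher \cite{Rad} carried this out for arbitrary networks of equilibria and periodic orbits. Such a reduction treats one itinerary at a time and leaves the equations to be solved. The most basic question that remains is how many periodic orbits can be present for one value of $\mu$.

In three or more dimensions there can be infinitely many, as Shil'nikov's saddle-focus shows. In two dimensions the question is at the core of two well-known problems, see \cite{Rou}. The second part of Hilbert's sixteenth problem asks for a bound on the number of limit cycles of a polynomial vector field in terms of its degree. The Hilbert--Arnold problem asks for a bound within each generic finite-parameter family of smooth vector fields with compact base. For elementary polycycles in the plane, bounds of the second kind are due to Ilyashenko and Yakovenko \cite{IY} and to Kaloshin \cite{Kal}. A recent preprint \cite{OAI} announces a uniform bound for planar polynomial vector fields of each degree, and a positive solution of the Hilbert--Arnold problem on the sphere is derived from it in \cite{HA}. For lower bounds in terms of the degree see \cite{CL,LQS,Lun}.

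In the plane a closed orbit crosses each transversal at most once. On a surface with a handle it can follow the same connection any number of times, so that a single network has to be studied for infinitely many itineraries. One might still expect a uniform bound. Return maps on a surface are injective and cannot fold. Moreover, for a circle diffeomorphism given by a trigonometric polynomial, the number of periodic orbits is bounded in terms of the degree, whatever their period \cite{Yak}.

The contribution of this article is to show that no such bound exists, already on the torus. If one may perturb the family, then many limit cycles are easily created from a vector field that is conjugate to a linear flow. Here the family is fixed, and it can be analytic or polynomial. We are not aware of an earlier example of this kind.

Several ingredients are borrowed. The description by itineraries follows \cite{Lin,Rad}. Lemma~\ref{l:dulac} on the passage near a saddle is known in much sharper forms \cite{MV,Rou}. Our unperturbed return map is a piecewise affine circle map with two break points, as in Herman's examples \cite{Her}, and its geometry is that of the contracting rotations in \cite{BC}. Alternating the stability on nested scales is the usual way to obtain limit cycles from a polycycle, see \cite{BGS} and the references there. In the plane this yields about one cycle per saddle. The new point is that two saddles can be used for this purpose arbitrarily often. All proofs are given in full, and none depends on \cite{OAI} or \cite{HA}.

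\subsection{Description of the main result}\label{s:descr}

The network consists of three blocks in cyclic order. In each block, a saddle splits the incoming orbits into two bundles, each bundle passes one further saddle, and a fourth saddle merges them again. In one block the two bundles go opposite ways around the torus and are merged in reverse order. There are fifteen connections, and the six splitting and merging saddles have zero trace, so the network has codimension $21$. The results are as follows.

\begin{enumerate}
\item \emph{In every transverse unfolding of this network, and for every $K\in\N$, there are arbitrarily small parameter values with at least $K$ hyperbolic limit cycles arbitrarily close to the network} (Theorem~\ref{t:main}).

\item \emph{On every closed surface other than the sphere, the projective plane and the Klein bottle there is a non-empty open set of $21$-parameter families in each of which the number of limit cycles is unbounded} (Corollary~\ref{c:HA}).

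\item \emph{The number of hyperbolic limit cycles of
\begin{equation}\label{e:trig}
\dot\theta=Q(\theta),\qquad \dot z=P(\theta,z),\qquad (\theta,z)\in(\R/2\pi\Z)^2,
\end{equation}
is unbounded as $P$ and $Q>0$ range over the real trigonometric polynomials of degree at most $15$ in $\theta$ and at most $3$ in $z$} (Theorem~\ref{t:trig}).
\end{enumerate}

The mechanism is the following. After rescaling, each block acts as a piecewise power map. When all exponents equal one, the parameters can be chosen so that an interval returns to itself by the identity after $N$ laps. Its images have the very different lengths $\lambda^m$, $0\le m<N$. As a result, many of them pass one and the same saddle at a distance that is tiny compared with their own length. When the exponent of that saddle is moved away from one, each such passage contributes a term of the type $x\log x$ to the Melnikov function, and each term sets in at its own scale. A continued fraction allows us to arrange that two saddles, perturbed in opposite directions, dominate in turn on as many scales as we wish.

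\begin{remark}
The $K$ limit cycles share one itinerary, of at most $6^{K+3}$ laps. Their homotopy class changes with $K$, which is why there is no conflict with the planar results. The numbers $21$ and $15$ have not been optimised. We do not decide the case of the Klein bottle, nor whether one can take $Q\equiv1$ in \eqref{e:trig} at the expense of a larger fixed degree.
\end{remark}

The network and the passage near a saddle are described in \S\ref{s:set}. In \S\ref{s:model} we count the periodic orbits of the reduced return map, which is the heart of the matter. The main theorem is stated and proven in \S\ref{s:bifeq}, and \S\ref{s:appl} contains the applications to the two problems above.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Setting and Preparation}\label{s:set}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We consider \eqref{e:ode} on a closed surface $M$, with $f$ of class $C^\infty$ in $u$ and $\mu$. The network lies in an oriented open subset of $M$, and its vertices are hyperbolic saddles. The \emph{ratio} of a saddle $p$ with eigenvalues $-\kappa^{\mathrm s}<0<\kappa^{\mathrm u}$ is $r(p):=\kappa^{\mathrm s}/\kappa^{\mathrm u}$. It depends smoothly on $\mu$.

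For each connection $q$ we fix a cross-section $\Sigma_q$. On it we use a coordinate $z$ that depends smoothly on $\mu$, increases towards the left of the flow, and vanishes on the stable separatrix of the vertex at which $q$ ends. The unstable separatrix of the vertex at which $q$ starts meets $\Sigma_q$ at a point $z=\mu_q$, called the \emph{splitting} of $q$.

If $q$ ends and $q'$ starts at the same saddle, we set $\sigma(q,q')=1$ if the path formed by $q$ and $q'$ turns left there, and $\sigma(q,q')=-1$ if it turns right. An orbit through a point of $\Sigma_q$ with small $z$ goes on to follow $q'$ precisely if $\sigma(q,q')z>0$.

\medskip\noindent\textsc{Notation.} \emph{For $r>0$ we write $[\zeta]^r:=\operatorname{sgn}(\zeta)|\zeta|^r$. The index $i\in\{1,2,3\}$ is taken modulo $3$. Formulae with $\pm$ hold with the upper and with the lower signs.}

\begin{hypothesis}\label{h:net}
At $\mu=0$ there are twelve distinct hyperbolic saddles $p_i$, $p_i^\pm$, $\hat p_i$ and fifteen connections
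\[
p_i\xrightarrow{\ q_i^\pm\ }p_i^\pm\xrightarrow{\ \hat q_i^\pm\ }\hat p_i\xrightarrow{\ q_{i+1}\ }p_{i+1}.
\]
The turns satisfy $\sigma(q_i,q_i^\pm)=\pm1$ for all $i$, and
\[
\sigma(\hat q_i^\pm,q_{i+1})=\pm1\quad\text{for }i=1,3,\qquad \sigma(\hat q_2^\pm,q_3)=\mp1 .
\]
The ratios satisfy $r(p_i)=r(\hat p_i)=1$ for all $i$, as well as $r(p_1^\pm)>1$, $r(p_2^\pm)>1$ and $r(p_3^\pm)<1$.
\end{hypothesis}

\begin{hypothesis}\label{h:trans}
We have $d=21$, and the map that assigns to $\mu$ the fifteen splittings and the six ratios $r(p_i)$, $r(\hat p_i)$ has an invertible derivative at $\mu=0$.
\end{hypothesis}

\begin{lemma}\label{l:exist}
On every closed surface other than the sphere, the projective plane and the Klein bottle there is a family that satisfies Hypotheses~\ref{h:net} and~\ref{h:trans}.
\end{lemma}

\begin{proof}
Such a surface contains a torus with a disc removed. It therefore suffices to construct the family near a graph in $\R^2/\Z^2$, and then to extend it arbitrarily.

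Put $x_i=(i-1)/3$, $p_i=(x_i,0)$ and $p_i^\pm=(x_i,\pm\frac18)$. Put $\hat p_i=(x_i+\frac16,0)$ for $i=1,3$ and $\hat p_2=(x_2+\frac16,\frac12)$. The connections $q_i^\pm$ are vertical segments. The arc $\hat q_i^\pm$ leaves $p_i^\pm$ eastwards and bends so as to arrive vertically at $\hat p_i$. For $i=1,3$ the two arcs bend towards each other. For $i=2$ they bend away from each other and meet on the far side of the torus. The arc $q_{i+1}$ leaves $\hat p_i$ eastwards and arrives at $p_{i+1}$ from the west. These arcs can be taken disjoint, and straight near the vertices, and they have the required turns.

Near each vertex take a linear saddle with the required ratio, which has the adjacent segments among its separatrices. Along each arc take a non-vanishing tangent field in the direction of the arc. Gluing by a partition of unity gives Hypothesis~\ref{h:net}.

For each connection add a multiple of a bump field that points to its left and is supported near one of its points. For each $p_i$ and $\hat p_i$ add a multiple of a cut-off linear field that is tangent to the separatrices and changes one eigenvalue. The derivative in Hypothesis~\ref{h:trans} is then diagonal with non-zero entries.
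\end{proof}

Let $q$ end and $q'$ start at the saddle $p$, and put $\sigma=\sigma(q,q')$. The passage from $\Sigma_q$ to $\Sigma_{q'}$ has the form
\begin{equation}\label{e:pass}
z\mapsto \mu_{q'}+\sigma D(\sigma z;\mu),\qquad \sigma z>0,
\end{equation}
with $D>0$. We need its leading term together with that of its derivative.

\begin{lemma}\label{l:dulac}
Let $r(\mu)$ be the ratio of $p$. There is $C>0$ such that, as $(z,\mu)\to(0,0)$ with $z>0$,
\[
D(z;\mu)=Cz^{r(\mu)}(1+o(1)),\qquad \partial_zD(z;\mu)=C\,r(0)\,z^{r(\mu)-1}(1+o(1)).
\]
\end{lemma}

\begin{proof}
Straighten the local invariant manifolds, smoothly in $\mu$, and rescale coordinates and time. On the square $[0,1]^2$ the equation then reads
\[
\dot x=-xG(x,y;\mu),\qquad \dot y=y,
\]
where $G>0$ is smooth and $G(0,0;\mu)=r(\mu)$. The passages from $\Sigma_q$ to $\{x=1\}$ and from $\{y=1\}$ to $\Sigma_{q'}$ are diffeomorphisms that depend smoothly on $\mu$ and respect the separatrices. They only affect $C$, so we may assume that $D$ is defined by the orbit from $(1,z)$ to $(D,1)$. Its travel time is $-\log z$.

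Write $G=r(\mu)+xG_1+yG_2$ with smooth $G_1$ and $G_2$. Integrating along the orbit gives
\[
\log D-r(\mu)\log z=-\int_D^1\frac{G_1}{G}\,\rmd x-\int_z^1G_2\,\rmd y .
\]
As $(z,\mu)\to(0,0)$ we have $D\to0$. On the orbit, $y\to0$ for each fixed $x>0$, and $x\to0$ for each fixed $y>0$. By dominated convergence the right hand side has a finite limit, which proves the first formula.

The variational equation of $\rmd\log x/\rmd\log y=-G$ yields
\[
\frac{z\,\partial_zD}{D}=G(1,z;\mu)\exp\Big(-\int_D^1\frac{\partial_xG}{G}\,\rmd x\Big)
\ \longrightarrow\ G(1,0;0)\,\frac{G(0,0;0)}{G(1,0;0)}=r(0),
\]
which proves the second.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The reduced return map}\label{s:model}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The following maps will arise as rescaled limits of the passage through one block.

\begin{definition}\label{d:fork}
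Let $E^-\subset(-\infty,0)$ and $E^+\subset(0,\infty)$ be compact intervals. A \emph{fork map} with exponent $r>0$ is a map $h:E^-\cup E^+\to\R$ of the form
\[
h(\zeta)=\alpha^\pm[\zeta]^r+\beta^\pm\quad\text{for }\zeta\in E^\pm,\qquad \alpha^\pm>0,\quad\beta^\pm\in\R,
\]
for which $h(E^-)$ and $h(E^+)$ are disjoint. It is \emph{straight} if $h(E^-)$ lies to the left of $h(E^+)$, and \emph{crossed} otherwise.
\end{definition}

A periodic orbit of a composition of fork maps is called \emph{interior} if along it each factor is evaluated only at interior points of its domain. Interior hyperbolic periodic orbits persist under $C^1$-small changes of the factors.

\begin{proposition}\label{p:model}
For all $K\in\N$ and $\eta>0$ there are fork maps $h_1,h_2,h_3$ with exponents in $(1-\eta,1+\eta)$, with $h_1,h_3$ straight and $h_2$ crossed, such that $h_3\circ h_2\circ h_1$ has at least $K$ interior hyperbolic periodic orbits.
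\end{proposition}

The proof occupies the rest of this section.

\subsection{A periodic piecewise affine map}

Let $n\in\{K+2,K+3\}$ be even. Define integers $g_t$ by
\[
g_{n+1}=0,\qquad g_n=1,\qquad g_{t-1}=6g_t-g_{t+1}\quad(t=n,\dots,1),
\]
and put $N:=g_0$. Then $g_{t-1}>5g_t$ and $N\le6^n$, and $g_1$ is coprime to $N$.

Let $0<\lambda\le\frac12$. Take open intervals $I_0,\dots,I_{N-1}$, where $I_m$ has length $\lambda^m$, and lay them side by side in the order
\[
I_0=(0,1),\quad I_{-g_1},\quad I_{-2g_1},\quad\dots,\quad I_{-(N-1)g_1},
\]
with indices modulo $N$. Each interval occurs once. Up to end points they fill $(0,L)$, where $L=\sum_m\lambda^m$. The left end point of $I_m$ is denoted by $z_m$.

Let $F$ map each $I_m$ onto $I_{m+1}$ by an increasing affine map. Then $F^N$ is the identity. With $c:=z_{N-1}$ we have $F=F_3\circ F_2$, where
\begin{equation}\label{e:F23}
F_2(z)=\begin{cases}\lambda(z-c),&z>c,\\ \lambda(z-c+L),&z<c,\end{cases}
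\qquad
F_3(w)=\begin{cases}\lambda^{-N}w,&w<\lambda^N,\\ w+1-\lambda^N,&w>\lambda^N.\end{cases}
\end{equation}
Indeed, going cyclically to the right from $c$ one meets $I_{N-1},I_{N-1-g_1},\dots$ The map $F_2$ contracts these by $\lambda$ and lays them side by side, starting at $0$. Their successors $I_0,I_{-g_1},\dots$ lie side by side in the same order. The lengths agree except for the first interval, and this is corrected by $F_3$.

\subsection{Records}

Let $1\le j<N$. Go through $I_j$ and the intervals to its right, up to the end of $(0,L)$. An index that is met is a \emph{record for $j$} if it is smaller than all indices met before. The \emph{gap} of a record is the preceding record minus the record itself, and the first record $j$ has gap $\infty$. Let $R_j(y)$ be the number of records for $j$ whose gap exceeds $y$. We use this for $j=N-1$ and for
\[
j':=2(g_2+g_4+\dots+g_n).
\]

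\begin{lemma}\label{l:rec}
For $1\le t\le n-1$ and $g_{t+1}<y<g_t$ we have
\[
R_{N-1}(y)=4t+2,\qquad R_{j'}(y)=1+2\lfloor t/2\rfloor .
\]
Hence $R_{N-1}(y)-4R_{j'}(y)=2(-1)^{t+1}$.
\end{lemma}

\begin{proof}
We first show that the gaps come from the greedy algorithm; this is the usual lattice argument for continued fractions. Put $k_0=0$, $k_1=1$, $k_{t+1}=6k_t-k_{t-1}$ and $v_t=(k_t,g_t)$. Then $v_{t+1}=6v_t-v_{t-1}$, the $k_t$ increase, and $k_{t+1}g_t-k_tg_{t+1}=N$ for all $t$.

The vectors $v_0=(0,N)$ and $v_1=(1,g_1)$ form a basis of the lattice
\[
\Lambda=\{(k,m)\in\Z^2: kg_1\equiv m \bmod N\},
\]
and hence so does each pair $v_t,v_{t+1}$. The cones spanned by these pairs cover the closed first quadrant, because $v_{n+1}=(N,0)$. Thus a non-zero point of $\Lambda$ in this quadrant is a non-negative integer combination of two consecutive $v_t$. In particular, it is at least as large as some $v_u$ in both coordinates.

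Let $1\le j<N$ and let $t$ be the least index with $g_t\le j$. The $k$-th interval to the right of $I_j$, counted cyclically, has the index $j-kg_1$ modulo $N$. This index is smaller than $j$ precisely if $(k,m)\in\Lambda$ for some $m$ with $1\le m\le j$. In that case $k\ge k_u$ and $m\ge g_u$ for some $u$, so that $u\ge t$ and $k\ge k_t$. Since $v_t\in\Lambda$, the first index smaller than $j$ is $j-g_t$. If it is positive, then it is met before $I_0$, that is, before the end of $(0,L)$.

Consequently, the finite gaps of the records for $j$ are the terms of the greedy expansion of $j$ in $g_1,\dots,g_n$, with the last term omitted. The recursion gives
\[
N-1=5g_1+(g_1-g_2-1),\qquad g_{t-1}-g_t-1=4g_t+(g_t-g_{t+1}-1),
\]
and $0\le g_t-g_{t+1}-1<g_t$. So the greedy expansion of $N-1$ is $5g_1+4(g_2+\dots+g_n)$. The definition of $j'$ is already its greedy expansion, since $2(g_t+g_{t+2}+\dots)<3g_t<g_{t-1}$. In both cases the omitted term is $g_n=1<y$. Counting the terms $g_u$ with $u\le t$, and adding one for the gap $\infty$, gives the claim.
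\end{proof}

\subsection{The Melnikov function}

Put $c':=z_{j'}$. For $b_0,b_1\in\R$ and small $\eps$ we perturb $F$ to $F^\eps=F_3^\eps\circ F_2^\eps\circ F_1^\eps$, where
\[
F_1^\eps(z)=c'+[z-c']^{1-4\eps},\qquad F_2^\eps(z)=F_2\big(c+[z-c]^{1+\eps}\big),
\]
\[
F_3^\eps(w)=\begin{cases}F_3(w)+\eps\,(b_0+b_1F_3(w)),&w<\lambda^N,\\ F_3(w),&w>\lambda^N.\end{cases}
\]
Let $\varphi(s):=s\log|s|$, with $\varphi(0)=0$. For $x\in I_0$ we have $F^m(x)=z_m+\lambda^mx$, and $F^{N-m}$ has slope $\lambda^{-m}$ on $I_m$. Therefore
\begin{equation}\label{e:mel}
(F^\eps)^N(x)=x+\eps\calM(x)+\calO(\eps^2)
\end{equation}
in $C^1$ on compact subsets of $I_0$, where
\[
\calM(x)=b_0+b_1x+\sum_{m=0}^{N-1}\lambda^{-m}\big(\varphi(z_m+\lambda^mx-c)-4\varphi(z_m+\lambda^mx-c')\big).
\]

\begin{lemma}\label{l:mel}
For sufficiently small $\lambda$ there are $b_0,b_1$ such that $\calM$ has at least $n-2$ simple zeros in $I_0$.
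\end{lemma}

\begin{proof}
Put $a_m=\lambda^{-m}(z_m-c)$ and $a_m'=\lambda^{-m}(z_m-c')$. Since $\lambda^{-m}\varphi(\lambda^ms)-\varphi(s)$ is linear in $s$, we can write
\[
\calM(x)=\tilde b_0+\tilde b_1x+\sum_{m=0}^{N-1}\big(\Phi(x,a_m)-4\Phi(x,a_m')\big),\qquad \Phi(x,a):=\varphi(x+a)-\varphi(a).
\]
The constants $\tilde b_0,\tilde b_1$ differ from $b_0,b_1$ by fixed amounts and are thus at our disposal. We start with $\tilde b_0=0$.

\step{1}{The size of $\Phi$.}
For $0<x\le\frac12$ and for $a\ge0$ or $a\le-1$ we claim that
\begin{equation}\label{e:Phi}
\big|\,\Phi(x,a)/x-\log\max\{x,|a|\}\,\big|\le2 .
\end{equation}
The quotient $\Phi(x,a)/x$ is the mean value of $1+\log|s+a|$ over $0\le s\le x$. If $a\le-1$, then $|a|/2\le|s+a|\le|a|$. If $a\ge0$, then $\max\{s,a\}\le s+a\le2\max\{x,a\}$, and the mean value of $\log s$ is $\log x-1$. In both cases \eqref{e:Phi} follows.

\step{2}{The size of $a_m$.}
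If $I_m$ lies to the left of $c$, then $a_m\le-1$. If $m=N-1$, then $a_m=0$. Otherwise $z_m-c$ is the total length of the intervals between $c$ and $I_m$. Let $m_*$ be the least index among these. Since $\lambda\le\frac12$,
\[
\lambda^{m_*-m}\le a_m\le2\lambda^{m_*-m}.
\]
If $m$ is not a record for $N-1$, then $m_*<m$ and $a_m\ge1$. If $m$ is a record, then $m_*-m$ is its gap.

Now let $x=\lambda^y$ with $y\ge1$. If $m$ is a record with gap $\tau\le\infty$, then
\[
\log\max\{x,|a_m|\}=\min\{y,\tau\}\log\lambda+\calO(1).
\]
For all other $m$ the left hand side equals $\log|a_m|$ and does not depend on $y$. The same statements hold for $a_m'$ and the records for $j'$. Here and in Step 3, $\calO(1)$ is uniform in $\lambda$ and $y$, for fixed $n$.

\step{3}{Sign changes.}
The sum of $\min\{y,\tau\}$ over the records for $j$ is a piecewise linear function of $y$ with slope $R_j(y)$. We choose $\tilde b_1=\tilde b_1(\lambda)$ so as to cancel all contributions to $\calM(x)/x$ that do not depend on $y$. Steps 1 and 2 then give
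\[
\frac{\calM(\lambda^y)}{\lambda^y}=Z(y)\log\lambda+\calO(1),\qquad
Z(y):=\int_1^y\big(R_{N-1}(s)-4R_{j'}(s)\big)\,\rmd s .
\]
By Lemma~\ref{l:rec}, for $1\le t\le n-1$,
\[
Z(g_t)=2\sum_{u=t}^{n-1}(-1)^{u+1}(g_u-g_{u+1}).
\]
The terms of this sum alternate in sign and decrease strictly in absolute value. Hence $Z(g_t)$ is non-zero and has the sign $(-1)^{t+1}$. Since $Z$ does not depend on $\lambda$, for small $\lambda$ the values of $\calM$ at the $n-1$ points $\lambda^{g_1}<\dots<\lambda^{g_{n-1}}$ alternate in sign.

This remains true for small $\tilde b_0$, and by Sard's theorem we can choose $\tilde b_0$ so that all zeros of $\calM$ in $I_0$ are simple.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:model}]
Fix $\lambda,b_0,b_1$ as in Lemma~\ref{l:mel}, and let $J\subset I_0$ be a compact interval that contains $n-2\ge K$ simple zeros of $\calM$ in its interior. By \eqref{e:mel}, for small $\eps\neq0$ the map $(F^\eps)^N$ has $K$ hyperbolic fixed points in $J$. Their orbits under $F^\eps$ visit each $I_m$ exactly once and are therefore distinct.

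We move the three singular points to the origin by setting
\[
h_1(\zeta)=F_1^\eps(c'+\zeta)-c,\qquad
h_2(\zeta)=F_2^\eps(c+\zeta)-\lambda^N,\qquad
h_3(\zeta)=F_3^\eps(\lambda^N+\zeta)-c'.
\]
Then $h_3\circ h_2\circ h_1$ is conjugate to $F^\eps$ by a translation. The $h_i$ are given by formulae as in Definition~\ref{d:fork}, with exponents $1-4\eps$, $1+\eps$ and $1$.

Choose compact intervals $E_i^\pm$, independently of $\eps$, so that $E_1^\pm\subset(-c',L-c')$, $E_2^\pm\subset(-c,L-c)$ and $E_3^\pm\subset(-\lambda^N,\lambda L-\lambda^N)$. Take them so large that, for $\eps=0$, the orbits starting in $J$ use only their interior points. By \eqref{e:F23}, for $\eps=0$ the maps $h_1,h_3$ are straight and $h_2$ is crossed. All these properties persist for small $\eps$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bifurcation equations}\label{s:bifeq}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

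Fix $i$ and a sign $\pm$. Let $z_0,z_1,z_2,z_3$ now denote the coordinates on the sections at $q_i$, $q_i^\pm$, $\hat q_i^\pm$, $q_{i+1}$, and let $\mu_1,\mu_2,\mu_3$ be the splittings of the last three connections. By \eqref{e:pass}, an orbit follows this branch of the $i$-th block if
\begin{equation}\label{e:bif}
z_1=\mu_1\pm D_0(\pm z_0;\mu),\qquad
z_2=\mu_2+\sigma D_1(\sigma z_1;\mu),\qquad
z_3=\mu_3+\hat\sigma D_2(\hat\sigma z_2;\mu),
\end{equation}
and the first arguments of $D_0,D_1,D_2$ are positive. Here $\sigma$ and $\hat\sigma$ are the turns at $p_i^\pm$ and $\hat p_i$. The bifurcation equations for an itinerary consist of one copy of \eqref{e:bif} for each passage through a block. Instead of solving them for each itinerary separately, we show that every lap can be made to act like the map of Proposition~\ref{p:model}.

\begin{theorem}\label{t:main}
Assume Hypotheses~\ref{h:net} and~\ref{h:trans}. For every $K\in\N$ and every neighbourhood $\mathcal U$ of the network there are arbitrarily small $\mu$ for which \eqref{e:ode} has at least $K$ hyperbolic limit cycles in $\mathcal U$.
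\end{theorem}

\begin{proof}
By Hypothesis~\ref{h:trans} we may use the fifteen splittings and the six ratios as parameters.

\step{1}{Choice of ratios and scales.}
Set $r(\hat p_i)=1$ and $r(p_i)=r_i$ with $|r_i-1|<\eta$. At zero splittings the network persists, and it is close to the original one for small $\eta$. Let $r_i^\pm$ be the corresponding ratio of $p_i^\pm$. For $\nu>0$ put
\[
e_1=1,\quad e_2=1+\nu,\quad e_3=1+2\nu,\qquad
s_i^\pm:=\frac{e_{i+1}-r_ie_i}{r_i^\pm-1}.
\]
If all $r_i=1$, then $s_i^\pm=\nu/(r_i^\pm-1)$ for $i=1,2$, and $s_3^\pm=2\nu/(1-r_3^\pm)$. By Hypothesis~\ref{h:net} these numbers lie in $(0,1)$ for small $\nu$. Fix such a $\nu$. For all sufficiently small $\eta$ we then have
\begin{equation}\label{e:s}
0<s_i^\pm<r_ie_i .
\end{equation}

For such an $\eta$ take $h_1,h_2,h_3$ from Proposition~\ref{p:model}, and let $r_i$ be the exponent of $h_i$. Choose $\gamma_i$ strictly between the two intervals $h_i(E_i^\pm)$. Since $h_1,h_3$ are straight and $h_2$ is crossed, Hypothesis~\ref{h:net} gives
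\begin{equation}\label{e:side}
\sigma(\hat q_i^\pm,q_{i+1})\,\big(h_i(\zeta)-\gamma_i\big)>0\qquad\text{for }\zeta\in E_i^\pm .
\end{equation}
From now on the six ratios are fixed, $\mu$ denotes the vector of splittings, and Lemma~\ref{l:dulac} is applied to this family.

\step{2}{Choice of splittings.}
Consider one of the six branches. We abbreviate $r=r_i$, $\rho=r_i^\pm$, $s=s_i^\pm$, $e=e_i$, $e'=e_{i+1}$ and $\gamma=\gamma_i$, and write $h_i(\zeta)=\alpha[\zeta]^r+\beta$ on $E_i^\pm$. Let $C_0,C_1,C_2$ be the constants of Lemma~\ref{l:dulac} for $D_0,D_1,D_2$. Since $\rho\ne1$, there is $k>0$ with
\begin{equation}\label{e:k}
C_0C_1C_2\,\rho\,k^{\rho-1}=\alpha .
\end{equation}
For small $\delta>0$ we require
\begin{equation}\label{e:mu}
\mu_1=\sigma k\delta^s,\qquad
\mu_2=\delta^{e'}\,\frac{\beta-\gamma}{C_2}-\sigma D_1(k\delta^s;\mu),\qquad
\mu_3=\delta^{e'}\gamma .
\end{equation}
The two branches of a block share $\mu_3$ and assign the same value to it. Thus \eqref{e:mu} prescribes nine splittings explicitly and imposes a fixed point equation on the other six.

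Let $\omega>0$ be smaller than all the numbers $e_i$, $s_i^\pm$ and $s_i^\pm r_i^\pm$. If $|\mu|\le\delta^\omega$ in the maximum norm, then all ratios differ by $\calO(\delta^\omega)$ from their values at $\mu=0$. Hence, for $|\log z|=\calO(|\log\delta|)$, we may replace $r(\mu)$ by $r(0)$ in Lemma~\ref{l:dulac}. In particular, all right hand sides in \eqref{e:mu} are $o(\delta^\omega)$. By Brouwer's theorem, for small $\delta$ there is a solution $\mu=\mu(\delta)$ with $|\mu|\le\delta^\omega$.

\step{3}{The limit of the passage through a block.}
Let $z_0=\delta^e\zeta$ with $\zeta\in E_i^\pm$. The following estimates are uniform in $\zeta$ as $\delta\to0$. Lemma~\ref{l:dulac} gives
\[
z_1-\mu_1=C_0\,\delta^{re}\big([\zeta]^r+o(1)\big).
\]
By \eqref{e:s} this is $o(\delta^s)$, so that $\sigma z_1=k\delta^s(1+o(1))>0$. We apply the mean value theorem to $D_1$ and use \eqref{e:k}, \eqref{e:mu} and $s(\rho-1)+re=e'$ to obtain
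\[
z_2=\delta^{e'}\,\frac{\beta-\gamma}{C_2}+C_1\rho\,(k\delta^s)^{\rho-1}(1+o(1))\,(z_1-\mu_1)
=\frac{\delta^{e'}}{C_2}\big(h_i(\zeta)-\gamma+o(1)\big).
\]
By \eqref{e:side} we have $\hat\sigma z_2>0$. Since $\hat p_i$ has ratio one, it follows that
\[
z_3=\delta^{e'}\big(h_i(\zeta)+o(1)\big).
\]
The chain rule and the second formula of Lemma~\ref{l:dulac} give
\[
\frac{\rmd z_3}{\rmd z_0}=C_0r\,(\delta^e|\zeta|)^{r-1}\cdot C_1\rho\,(k\delta^s)^{\rho-1}\cdot C_2\,(1+o(1))
=\delta^{e'-e}\,h_i'(\zeta)\,(1+o(1)).
\]
Thus, in the coordinates $\delta^{-e_i}z$ on $\Sigma_{q_i}$, the passage through the $i$-th block converges to $h_i$ in $C^1(E_i^-\cup E_i^+)$.

\step{4}{Conclusion.}
For small $\delta$, the $K$ interior hyperbolic periodic orbits of $h_3\circ h_2\circ h_1$ continue to $K$ distinct hyperbolic periodic orbits of the return map to $\Sigma_{q_1}$. They correspond to $K$ distinct hyperbolic limit cycles. Taking first $\eta$ and then $\delta$ small, we make the parameter value as small as we like and place the limit cycles in $\mathcal U$.
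\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications}\label{s:appl}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The Hilbert--Arnold problem on surfaces}

We consider smooth families whose base is a closed ball in $\R^{21}$, with the $C^\infty$ topology.

\begin{corollary}\label{c:HA}
Let $M$ be a closed surface other than the sphere, the projective plane and the Klein bottle. There is a non-empty open set of $21$-parameter families of vector fields on $M$ in each of which the number of hyperbolic limit cycles is unbounded.
\end{corollary}

\begin{proof}
Start from the family of Lemma~\ref{l:exist}. For a nearby family, the saddles and compact pieces of their separatrices persist, and the map in Hypothesis~\ref{h:trans} changes little in $C^1$. By the inverse function theorem there is a parameter value near $0$ at which all splittings vanish and the six ratios equal one. The turns, the strict inequalities and the transversality persist. So both hypotheses hold at this parameter value, and Theorem~\ref{t:main} applies.
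\end{proof}

Since the set is open, it contains polynomial families whenever these make sense.

\begin{corollary}
Let $M=\{S=0\}\subset\R^3$ be a compact connected surface of positive genus, where $S$ is a polynomial with $\nabla S\ne0$ on $M$. There is a degree for which the polynomial vector fields tangent to $M$ have arbitrarily many hyperbolic limit cycles on $M$.
\end{corollary}

\begin{proof}
Write a family from Corollary~\ref{c:HA} as $\nabla S\times V(u;\mu)$ with smooth $V$, and approximate $V$ in the $C^\infty$ topology by a polynomial in $(u,\mu)$.
\end{proof}

\subsection{Trigonometric polynomial vector fields}

Finally, we realise the map of Proposition~\ref{p:model} without equilibria and with an explicit degree. An \emph{elementary map} of the circle $\R/2\pi\Z$ is the time-one map of $\dot z=v(z)$, where $v$ is a real trigonometric polynomial of degree at most $3$. Points of the circle near $0$ are identified with small real numbers.

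\begin{lemma}\label{l:elem}
For every fork map $h$ there are compositions $H_\delta$ of five elementary maps such that $\delta^{-1}H_\delta(\delta\zeta)\to h(\zeta)$ in $C^1(E^-\cup E^+)$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Let $r$ be the exponent of $h$, and choose $\gamma$ strictly between $h(E^-)$ and $h(E^+)$. Near $\pm\pi/2$ we use the coordinate $w$ defined by $z=\pm\pi/2+\delta w$. All limits are in $C^1$ on the intervals concerned.

\step{1}{Separating the two intervals (one map).}
The field $v(z)=\sin z\cos z\,(r+(1-r)\cos z)$ is odd and is positive on $(0,\pi/2)$, with $v'(0)=1$ and $v'(\pi/2)=-r$. On that interval $1/v$ has the primitive
\[
\log z-r^{-1}\log(\pi/2-z)+\chi(z),
\]
where $\chi$ is smooth on $[0,\pi/2]$. Hence, for a suitable constant $T_0$, the flow for the time $(1+1/r)\log(1/\delta)+T_0$ takes $z=\delta\zeta$, $\zeta\in E^\pm$, to a point near $\pm\pi/2$ with
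\[
w\to-1/[\zeta]^r .
\]

\step{2}{Acting on each interval separately (two maps).}
The map that sends $-1/[\zeta]^r$ to $-1/(h(\zeta)-\gamma)$ for $\zeta\in E^\pm$ is an increasing M\"obius map on a compact interval that does not contain its pole. Fix $w_0$ in this interval and put $\xi=w-w_0$. Up to a subsequent translation, the map is $\xi\mapsto a\xi/(1+b\xi)$, where $a>0$ and $1+b\xi>0$ on the interval.

This is the time-one map of $\dot\xi=A\xi+B\xi^2$ for suitable $A$ and $B$, because $1/\xi$ solves an affine equation. The solutions do not blow up in between, since $1/\xi$ is monotone in time and has the same sign at times $0$ and $1$. Thus the M\"obius map is a composition of two time-one maps of fields of the form $c_0^\pm+c_1^\pm w+c_2^\pm w^2$, the second of which is constant.

A non-zero trigonometric polynomial of degree at most $3$ has at most six zeros, counted with multiplicity. So its $2$-jets at the two points $\pm\pi/2$ can be prescribed, and it can be chosen to depend linearly on these data. Let $v$ have the value $\delta c_0^\pm$, the first derivative $c_1^\pm$ and the second derivative $2c_2^\pm/\delta$ at $\pm\pi/2$. Its coefficients are $\calO(1/\delta)$, and hence
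\[
\delta^{-1}v(\pm\pi/2+\delta w)=c_0^\pm+c_1^\pm w+c_2^\pm w^2+\calO(\delta)
\]
in $C^2$ on compact sets. After two elementary maps of this kind we therefore have
\[
w\to-1/(h(\zeta)-\gamma).
\]

\step{3}{Merging (two maps).}
The flow of $-\sin z\cos z$ for the time $2\log(1/\delta)$ preserves the four quadrants of the circle and multiplies $\tan z$ by $\delta^2$. Afterwards $\delta^{-1}\tan z\to h(\zeta)-\gamma$.

If $h$ is straight, then before this flow both intervals lie in $(-\pi/2,\pi/2)$, and both end up near $0$. If $h$ is crossed, then both lie in the opposite half of the circle and end up near $\pi$. A rotation by $\delta\gamma$, respectively by $\pi+\delta\gamma$, completes the construction.
\end{proof}

\begin{theorem}\label{t:trig}
For every $K\in\N$ there are real trigonometric polynomials $Q(\theta)>0$ and $P(\theta,z)$, of degree at most $15$ in $\theta$ and at most $3$ in $z$, such that \eqref{e:trig} has at least $K$ hyperbolic limit cycles.
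\end{theorem}

\begin{proof}
Apply Lemma~\ref{l:elem} to the three maps of Proposition~\ref{p:model}, with a common small $\delta$. This gives a composition $H$ of fifteen elementary maps with at least $K$ hyperbolic periodic orbits. Let $v_1,\dots,v_{15}$ be their vector fields, in the order of application.

For $0<\rho<1$ put $\theta_j=2\pi j/16$ and $Q_j(\theta)=1-2\rho\cos(\theta-\theta_j)+\rho^2>0$, and consider
\begin{equation}\label{e:poisson}
\frac{\rmd z}{\rmd\theta}=\sum_{j=1}^{15}\frac{1-\rho^2}{2\pi Q_j(\theta)}\,v_j(z).
\end{equation}
The $j$-th coefficient is a Poisson kernel. It is positive with integral one, and its integral outside any neighbourhood of $\theta_j$ tends to zero as $\rho\to1$.

Divide $[0,2\pi]$ into fifteen intervals, the $j$-th of which contains $\theta_j$ in its interior. On the $j$-th interval the $j$-th term alone generates the flow of $v_j$ for the time $1+o(1)$, and the coefficients of the other terms tend to zero in $L^1$. By Gronwall's inequality, applied to \eqref{e:poisson} and to its variational equation, the return map from $\theta=0$ to $\theta=2\pi$ converges to $H$ in $C^1$. So for $\rho$ close to $1$ it has at least $K$ hyperbolic periodic orbits.

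Let $Q=Q_1\cdots Q_{15}$, and let $P$ be $Q$ times the right hand side of \eqref{e:poisson}. These are trigonometric polynomials of the stated degrees, and \eqref{e:trig} has the same orbits as \eqref{e:poisson}.
\end{proof}

\end{document}
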